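# Exact order of imbalance in sequential randomization with continuous covariates

Claude

*Autonomous unpublished manuscript*

**Abstract.** Patients arrive one at a time with independent covariates, uniform on the $d$-dimensional unit cube, and each is assigned at once to one of two treatments. How small can the treatment imbalance be kept, over all boxes and throughout a trial of size $N$? This is the online Tusnády problem, known for $d=1$ as online interval discrepancy. Earlier bounds place the answer between $(\log N)^{d/2}$ and $(\log N)^{d+1/2}$. We prove that it has order $(\log N)^{d+1/2}$ in every dimension. When only the $d$ margins must be balanced, the order is $\sqrt d\,(\log N)^{3/2}$. The proof extends the trade-off between bias and imbalance in Efron's biased coin design to all scales of the cube at once. It also shows that online thinning and two-choice sampling cannot match the discrepancy of the Halton sequence.

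## 1. Introduction

Efron (1971) proposed to keep the two arms of a sequential trial close in size by tossing a coin that favors the smaller arm with probability $p$. Markaryan and Rosenberger (2010) found the exact law of the imbalance and the exact covariances of the assignments. Their covariance formula follows the effect of an assignment until the imbalance first returns to zero. With $\beta=2p-1$, their limiting variance is asymptotic to $1/(2\beta^2)$ as $\beta\to0$. A coin of bias $\beta$ thus needs about $\beta^{-2}$ steps to absorb a typical fluctuation, and it cannot hold the imbalance below order $1/\beta$. We apply this principle to a problem in which one coin must balance many overlapping strata.

Let $X_1,X_2,\ldots$ be independent covariates in $[0,1)^d$. A *sequential procedure* chooses the assignment $T_n\in\{-1,1\}$ from $X_1,\ldots,X_n$ and its own random numbers. It may know the trial size $N$ and the law of the covariates. A *box* is a product of $d$ subintervals of $[0,1)$. Put

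$$
D_n(B)=\sum_{i=1}^n T_i\,1\{X_i\in B\},\qquad \Delta_n=\sup_{B\text{ a box}}|D_n(B)|. \tag{1.1}
$$

The *online Tusnády problem* asks how small $\max_{n\le N}\Delta_n$ can be made when the covariates are uniform. In the *$d$-dimensional interval problem*, only boxes that restrict a single coordinate are counted, and we write $\Delta_n^{\rm mar}$ for the resulting supremum. This is the continuous analogue of the marginal balance sought by Pocock and Simon (1975).

Jiang, Kulkarni and Singla (2019) obtained a subpolynomial bound for intervals. Bansal, Jiang, Singla and Sinha (2020) proved the upper bound $O_d((\log N)^{2d+1})$ and the lower bound $\Omega_d((\log N)^{d/2})$ for boxes. For margins their bounds were $O(d\log^3N)$ and $\Omega(\sqrt{d\log(N/d)})$. Later work lowered the upper bounds [Bansal et al. (2021), Alweiss, Liu and Sawhney (2021)]. The sub-Gaussian signings of Kulkarni, Reis and Rothvoss (2024) and Aden-Ali (2026) now give $O_d((\log N)^{d+1/2})$ and $O(\sqrt d(\log N)^{3/2})$. To our knowledge the lower bounds have not been improved, so that even for one covariate the exponent was known only to lie between $1/2$ and $3/2$.

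We close both gaps by proving matching lower bounds. As in the analysis of the biased coin, we compute the covariance between the imbalance and recent assignments. We do so at many scales simultaneously and combine the scales in a nonnegative test function. Test functions of this kind go back to Roth (1954) and to the Riesz products of Halász (1981). Ours are random, and their second moments are computed as for multiplicative chaos [Kahane (1985)]. The exponent $3/2$ also occurs in the lower bound of Bairaktari and Larsen (2026) for private continual counting, which we do not use.

Section 2 states the results. Section 3 describes a procedure that attains the bounds. Section 4 treats coins of limited bias, selection bias and selective sampling, and Section 5 concludes. The lower bounds are proved in Appendices A–C.

## 2. Exact order of the imbalance

We use the following conventions.

1. The norm $\|\cdot\|$ and inner product $\langle\cdot,\cdot\rangle$ are those of $L^2([0,1)^d)$, and $|B|$ is the volume of $B$.
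2. For a function $G$, we write $D_n(G)=\sum_{i\le n}T_iG(X_i)$.
3. Positive constants $c$ and $C$ may change from line to line. Unless stated otherwise, they depend only on $d$ and the density bound $\Lambda$ below, as does the meaning of "large."

The lower bound does not require independent covariates. A *signed sequence with density bound $\Lambda\ge1$* is a process $(X_n,T_n)$ in $[0,1)^d\times\{-1,1\}$, adapted to a filtration $(\mathcal F_n)$, such that $X_n$ has a density $\lambda_n\le\Lambda$ given $\mathcal F_{n-1}$. Its *bias function* and *bias* at step $n$ are

$$
a_n(x)=\lambda_n(x)\,E(T_n\mid\mathcal F_{n-1},X_n=x),\qquad b_n=\Big\|a_n-\int a_n\Big\|.
$$

We always have $|a_n|\le\Lambda$ and $b_n\le\Lambda$. We measure imbalance up to a multiple of volume:

$$
\Delta_n^\circ=\inf_{z\in\mathbb R}\ \sup_B\big|D_n(B)-z|B|\big|\le\Delta_n .
$$

**Theorem 2.1.** *Let $d\ge1$, let $N$ be large and let $N^{-1/10}\le\beta\le\Lambda$. Every signed sequence with density bound $\Lambda$ and with $b_n\le\beta$ for all $n$ satisfies*

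$$
P\Big(\max_{n\le N}\Delta_n^\circ\le \frac c\beta\,(\log N)^{d+1/2}\Big)\le 2^{-\lfloor\sqrt N\rfloor}. \tag{2.1}
$$

*Proof.* See Appendix A. ∎

The choice $\beta=\Lambda$ places no restriction on the procedure. It gives the solution of the online Tusnády problem.

**Theorem 2.2.** *Let $d\ge1$, let $N$ be large, and let the covariates be i.i.d. with a density at most $\Lambda$. Every sequential procedure has*

$$
\max_{n\le N}\Delta_n\ge c(\log N)^{d+1/2}
$$

*with probability at least $1-2^{-\lfloor\sqrt N\rfloor}$. Some sequential procedure has $\max_{n\le N}\Delta_n\le C(\log N)^{d+1/2}$ with probability at least $1-1/N$.*

*Proof.* The first claim is Theorem 2.1 with $\beta=\Lambda$. The second is proved in Section 3. ∎

For margins we also determine the dependence on the number of covariates.

**Theorem 2.3.** *There are absolute constants $c$, $C$ and $N_0$ with the following property. Let $N\ge N_0$ and $1\le d\le N^{1/5}$, and let the covariates be i.i.d. uniform. Every sequential procedure has*

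$$
\max_{n\le N}\Delta_n^{\rm mar}\ge c\sqrt d\,(\log N)^{3/2}
$$

*with probability at least $1-2^{-\lfloor\sqrt N\rfloor}$. Some sequential procedure has $\max_{n\le N}\Delta^{\rm mar}_n\le C\sqrt d(\log N)^{3/2}$ with probability at least $1-1/N$.*

*Proof.* See Appendix A for the first claim and Section 3 for the second. ∎

The following heuristic explains the exponent. Put $k=\log N$. A patient belongs to about $k^d$ relevant dyadic boxes, one of each shape, and we can attach orthogonal contrasts to these boxes. By Bessel's inequality, one assignment can give a typical contrast a bias of only $k^{-d/2}$. Each contrast then behaves like the imbalance of Efron's design with that bias, and has size $k^{d/2}$. A general box collects $k^d$ such terms, for a standard deviation of $k^d$. The worst box is larger by a factor $\sqrt k$.

## 3. Computational considerations

The upper bounds follow from a known signing algorithm and the usual dyadic decomposition. We include the reduction for completeness.

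**Proposition 3.1** [Kulkarni, Reis and Rothvoss (2024), Aden-Ali (2026)]. *There are an absolute constant $K_0$ and a randomized online algorithm with the following property. Given any fixed sequence $v_1,\ldots,v_N$ in the Euclidean unit ball of $\mathbb R^h$, it chooses signs such that $V_n=\sum_{i\le n}T_iv_i$ satisfies*

$$
E\exp(u'V_n)\le\exp(K_0\,u'u)\qquad\text{for all } n\le N,\ u\in\mathbb R^h .
$$

Aden-Ali's algorithm takes $O(h)$ operations per step. Let $L=\lceil4\log_2N\rceil$ and proceed as follows.

1. Index the coordinates of $\mathbb R^h$ by the dyadic boxes whose sides have length at least $2^{-L}$.
2. When $X_n$ arrives, form the indicator vector of the $(L+1)^d$ such boxes that contain it. Normalize this to a unit vector $v_n$.
3. Let $T_n$ be the sign that Proposition 3.1 gives to $v_n$.

For fixed $d$, the running time is polynomial in $N$.

Condition on the covariates. A box $B$ with corners on the grid of mesh $2^{-L}$ is a disjoint union of at most $(2L)^d$ dyadic boxes. Hence $D_n(B)=u'V_n$ for a vector $u$ of length at most $(2L)^d$, and

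$$
P\big(|D_n(B)|>z(2L)^d\big)\le2\exp(-z^2/4K_0).
$$

There are at most $N4^{dL}$ pairs $(n,B)$. With $z=C\sqrt L$, none violates the bound, except with probability $1/(2N)$.

The probability that two covariates fall in the same grid interval in some coordinate is at most $d\Lambda N^22^{-L}\le1/(2N)$. Outside this event, rounding a box to the grid changes its imbalance by at most $2d$. This proves the upper bound in Theorem 2.2.

For Theorem 2.3, use instead the $d(L+1)$ dyadic intervals that contain the coordinates of $X_n$. The vector $u$ then has length at most $2L\sqrt d$. There are at most $dN4^L$ constraints, and rounding costs at most 2. The same argument gives the stated bound.

## 4. Applications to clinical trials and sampling

### 4.1. Coins of limited bias

Trials often keep all assignment probabilities away from 0 and 1. The next result gives a lower bound on the cost of this restriction.

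**Corollary 4.1.** *Let the covariates be i.i.d. uniform and let $N$ be large. Suppose that each assignment probability, given the past and the new covariate, lies in $[1-p,p]$, where $2p-1\ge N^{-1/10}$. Then, with probability at least $1-2^{-\lfloor\sqrt N\rfloor}$,*

$$
\max_{n\le N}\Delta_n\ge\frac{c\,(\log N)^{d+1/2}}{2p-1}.
$$

*Proof.* Here $|a_n|\le2p-1$, so Theorem 2.1 applies with $\beta=2p-1$. ∎

### 4.2. Selection bias

Following Blackwell and Hodges (1957), consider an investigator who guesses each assignment from the past and the new covariate. For uniform covariates, the best guess is correct with probability $\frac12+\frac12E\int|a_n|$. Also $b_n^2\le\int|a_n|$.

Suppose the excess over $1/2$, averaged over the trial, is at most $\zeta$, where $N^{-1/2}\le\zeta\le1/2$. Proposition A.1 below, with $\beta^2=2\zeta$, then shows that the imbalance reaches $c\,\zeta^{-1/2}(\log N)^{d+1/2}$ with probability at least $1/2$.

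### 4.3. Thinning and two choices

Dwivedi, Feldheim, Gurel-Gurevich and Ramdas (2019) study a sampler who sees independent uniform points and may reject some of them, but never two in a row. They construct a strategy whose first $n$ retained points have discrepancy

$$
\operatorname{disc}_n=\sup_B\big|\#\{i\le n:X_i\in B\}-n|B|\big|=O((\log n)^{2d+1}).
$$

The deterministic sequence of Halton (1960) has $\operatorname{disc}_n=O((\log n)^d)$. No thinning strategy can do as well.

**Corollary 4.2.** *Suppose each $X_n$ is selected, by any rule, from $\Lambda$ fresh independent uniform candidates. Then, almost surely,*

$$
\limsup_{n\to\infty}\frac{\operatorname{disc}_n}{(\log n)^{d+1/2}}\ge c .
$$

*Thinning and two-choice sampling are included, with $\Lambda=2$.*

*Proof.* The selected point has conditional density at most $\Lambda$. Take $T_n=1$ for all $n$, so that $\Delta_n^\circ\le\operatorname{disc}_n$. Apply Theorem 2.1 with $\beta=\Lambda$ and the Borel–Cantelli lemma. ∎

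## 5. Conclusions

For any fixed number of continuous covariates, the least imbalance that can be maintained throughout a trial is now determined up to a constant factor. The lower bound holds for procedures that know the covariate law and the trial size, and it places no limit on their computation.

Three questions remain. Our constants are not sharp. The procedure of Section 3 is not guaranteed to use a coin of limited bias, so we have not proved upper bounds matching Corollaries 4.1 and 4.2. Finally, our results concern balance at all times. A procedure that needs balance only at one known final time may do better.

## Appendix A. Proofs of Theorems 2.1 and 2.3

Both lower bounds follow from a statement about one block of assignments.

**Proposition A.1.** *Let $M$ be large and $M^{-1/4}\le\beta\le\Lambda$. If a signed sequence with density bound $\Lambda$ satisfies $M^{-1}\sum_{n\le M}Eb_n^2\le\beta^2$, then*

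$$
P\Big(\max_{n\le M}\Delta^\circ_n\le\frac c\beta(\log M)^{d+1/2}\Big)<\frac12 .
$$

We first couple the sequence to a completely randomized one. Let $\mu_n$ be the law of $(X_n,T_n)$ given $\mathcal F_{n-1}$, and let $\mu$ be the uniform law on $[0,1)^d\times\{-1,1\}$. Put $\varepsilon=1/(2\Lambda)$, so that $\varepsilon\mu_n\le\mu$.

Using fresh random numbers, set $(U_n,\sigma_n)=(X_n,T_n)$ with probability $\varepsilon$. Otherwise draw $(U_n,\sigma_n)$ from $(\mu-\varepsilon\mu_n)/(1-\varepsilon)$, independently of $(X_n,T_n)$ given the past. Add these random numbers to $\mathcal F_n$, which leaves the laws $\mu_n$ unchanged. Given $\mathcal F_{n-1}$, the pair $(U_n,\sigma_n)$ has law $\mu$. These pairs are therefore i.i.d., whatever the procedure.

The following covariance identity separates the effect of the bias from that of the new fluctuation.

**Lemma A.1.** *Let $G(x)$ and $H(u,x)$ be bounded and $\mathcal F_{n-1}$-measurable, and put $G^+=G+\sigma_nH(U_n,\cdot)$. Then*

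$$
E\big(D_n(G^+)-D_{n-1}(G)\mid\mathcal F_{n-1}\big)=\langle a_n,G\rangle+\Gamma_n(H), \tag{A.1}
$$

*where*

$$
\Gamma_n(H)=\varepsilon\Big(\int\lambda_n(x)H(x,x)\,dx-\iint a_n(u)a_n(x)H(u,x)\,du\,dx\Big).
$$

*Proof.* The increment equals

$$
T_nG(X_n)+\sigma_nD_{n-1}(H(U_n,\cdot))+T_n\sigma_nH(U_n,X_n).
$$

The first term has conditional mean $\langle a_n,G\rangle$, and the second has conditional mean zero. For the third, the joint law of $(X_n,T_n)$ and $(U_n,\sigma_n)$ is $\varepsilon\mu_n$ on the diagonal plus the product $\mu_n\otimes(\mu-\varepsilon\mu_n)$. The part $\mu_n\otimes\mu$ contributes zero. The other two parts give $\Gamma_n(H)$. ∎

We will run a test from each starting time, passing from fine scales to coarse ones. Let $R=8$ if $d=1$, and $R=2$ if $d\ge2$. Fix an even integer $k$ and an integer $m\ge k^{d-1}$. After a starting time $s$, lay out consecutive windows of time

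$$
W^s_k,\ W^s_{k-1},\ \ldots,\ W^s_{k/2},\qquad W_j^s\text{ of length } mR^j .
$$

They cover the times $s+1,\ldots,s+\ell$, where $\ell\le2mR^k$. Assume $\ell\le M/2$, and let $s$ range over $0,\ldots,M-\ell$. For given $n$ and $j$, at most $mR^j$ starting times have $n\in W^s_j$.

For $A\ge1$, let $\tau$ be the first $n$ with $\Delta^\circ_n>A$. Then $\{n\le\tau\}\in\mathcal F_{n-1}$, and $\Delta_n^\circ\le2A$ on this event.

**Lemma A.2.** *Let $k$ be large and suppose $P(\tau>M)\ge1/2$. For each $s$ and each $s<n\le s+\ell$, there are an $\mathcal F_{n-1}$-measurable function $G_n^s$ with $\int G_n^s=0$ and a random variable $\Gamma_n^s$ such that*

$$
\sum_s\sum_nE\,1\{n\le\tau\}\big(\langle a_n,G^s_n\rangle+\Gamma^s_n\big)\le CMA, \tag{A.2}
$$

$$
E\,1\{n\le\tau\}\,\Gamma_n^s\ge c\,m^{-1/2}k^{(d-1)/2}R^{-j}\qquad\text{for } n\in W_j^s, \tag{A.3}
$$

$$
E\Big\|\sum_sG^s_n\Big\|^2\le Cm^2k\qquad\text{for each } n. \tag{A.4}
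$$

*Terms with $n\notin(s,s+\ell]$ are taken to be zero.*

*Proof.* See Appendix B for $d=1$ and Appendix C for $d\ge2$. ∎

*Proof of Proposition A.1.* Let $k$ be the largest even integer with $8^k\le M^{1/4}$. Let $m=\lceil\eta k^d/\beta^2\rceil$, where $0<\eta<1$ is a constant chosen below. For large $M$,

$$
k^{d-1}\le m\le2\eta k^d/\beta^2,\qquad \ell\le4k^dM^{3/4}\le M/2 .
$$

Suppose that $A\ge1$ and $P(\tau>M)\ge1/2$. There are at least $M/2$ starting times, each with at least $k/2$ windows. By (A.3), the terms $\Gamma^s_n$ contribute at least $cM\sqrt m\,k^{(d+1)/2}$ to the left side of (A.2).

Since each $G_n^s$ has integral zero, we may replace $a_n$ by $a_n-\int a_n$ in the remaining terms. By Cauchy–Schwarz and (A.4), their total is at most

$$
\sum_{n\le M}(Eb_n^2)^{1/2}(Cm^2k)^{1/2}\le CM\beta m\sqrt k
$$

in absolute value. Consequently

$$
A\ge\sqrt m\,k^{(d+1)/2}\big(c_1-C_1\beta\sqrt m\,k^{-d/2}\big),
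$$

where $c_1$ and $C_1$ do not depend on $\eta$. Choose $\eta$ so that $C_1\sqrt{2\eta}\le c_1/2$. Then $A\ge\frac12c_1\sqrt\eta\,k^{d+1/2}/\beta$.

Now take $A$ to be half of this last quantity, which is at least 1 for large $M$. The supposition $P(\tau>M)\ge1/2$ must then fail. ∎

*Proof of Theorem 2.1.* Put $M=\lfloor\sqrt N\rfloor$ and consider the first $M$ blocks of length $M$. For large $N$ we have $\beta\ge M^{-1/4}$. Given its past, each block is a signed sequence that satisfies the hypothesis of Proposition A.1. Its own imbalance $\Delta^\circ$ therefore exceeds $A=c\beta^{-1}(\log M)^{d+1/2}$ at some time, with conditional probability at least $1/2$.

If $\Delta_n^\circ\le A/2$ for all $n\le N$, the triangle inequality shows that this happens in no block. That event has probability at most $2^{-M}$. ∎

*Proof of the lower bound in Theorem 2.3.* For each coordinate $l$, the pairs $(X_{nl},T_n)$ form a one-dimensional signed sequence with $\Lambda=1$. Its centered bias function is the projection of $a_n$ onto the functions of $x_l$ that have integral zero. These $d$ subspaces are orthogonal, so the corresponding biases satisfy

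$$
\sum_{l=1}^d b_{nl}^2\le\|a_n\|^2\le1 .
$$

Use the same blocks as above. Given the past of a block, some coordinate has mean squared bias at most $1/d$ on average over that block. Apply the one-dimensional Proposition A.1 to this coordinate, with $\beta=d^{-1/2}\ge N^{-1/10}$. The constants are absolute, and the proof ends as before. ∎

## Appendix B. Proof of Lemma A.2 for one covariate

Let $\psi$ take the values $1,-1,-1,1,-1,1,1,-1$ on the successive eighths of $[0,1)$. This is the Prouhet–Thue–Morse pattern, and it is orthogonal to $1$, $x$ and $x^2$. Put $\varphi(x)=\int_x^1\psi$, and extend both functions by zero. Then $|\varphi|\le1$, $\varphi$ is orthogonal to $1$ and $x$, and $\varphi$ is affine and nonconstant on each eighth.

An *interval of level $j$* is an 8-adic interval $J$ of length $8^{-j}$. Let $\psi_J$ and $\varphi_J$ be the copies of $\psi$ and $\varphi$ on $J$, with the same heights. Then $\int_x^1\psi_J=8^{-j}\varphi_J(x)$. The functions $\varphi_J$ are mutually orthogonal, because each is affine on every interval of higher level.

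Choose $0<\kappa<1$ so that $\{x\in[0,1):\varphi(x)^2<2\kappa\}$ has measure at most $1/(2\Lambda)$. Since $\lambda_n\le\Lambda$, for every $j$ we have

$$
\int\lambda_n\sum_{J\text{ of level }j}\varphi_J^2\ge\kappa. \tag{B.1}
$$

Put $\theta=\kappa/8$. Choose $0<\delta\le\theta/2$ with $4\Lambda\delta^2/\theta^2\le\kappa/8$, and set $\gamma=\delta/\sqrt m$.

Fix $s$. Give each interval $J$ of level $j\in[k/2,k]$ a counter $Y_J$, initially zero. Call $J$ *live* while $|Y_J|\le\theta/2$. At each time $n\in W^s_j$, add $\gamma\sigma_n\varphi_J(U_n)$ to the counter of every live interval of level $j$.

Each counter is a martingale with $|Y_J|\le\theta$ and $EY_J^2\le\gamma^2m8^j|J|=\delta^2$. Hence, at any time,

$$
P(J\text{ is not live})\le4\delta^2/\theta^2 . \tag{B.2}
$$

Using the counters at time $n$, define

$$
f_j=\sum_{J\text{ of level }j}Y_J\psi_J,\qquad\Psi_n=\prod_{j=k/2}^k(1+f_j)\ge0 .
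$$

The factors of level less than $i$ are constant on each interval of level $i$. Telescoping therefore gives

$$
\prod_{i\ge j}(1+f_i)=1+\sum_{i\ge j}\ \sum_{I\text{ of level }i}w_I\psi_I,\qquad|w_I|\le\theta2^{i-j}. \tag{B.3}
$$

In particular, $\int\Psi_n=1$ and $\Psi_n-1$ is orthogonal to $x$.

For $n\in W_j^s$, put $G^s_n(x)=\int_x^1(\Psi_{n-1}-1)$. At this time $f_i=0$ for $i<j$, so (B.3) gives

$$
G_n^s=\sum_{i\ge j}8^{-i}\sum_{I\text{ of level }i}w_I\varphi_I . \tag{B.4}
$$

Thus $\int G_n^s=0$. Replacing $\Psi_{n-1}$ by $\Psi_n$ adds $\sigma_nH(U_n,\cdot)$ to $G_n^s$, where

$$
H(u,x)=\gamma\sum_{J\text{ live, of level }j}\varphi_J(u)h_J(x),\qquad h_J(x)=\int_x^1\psi_J\prod_{i>j}(1+f_i).
$$

Set $\Gamma_n^s=\Gamma_n(H)$.

*Proof of (A.2).* Let

$$
Z_n=\int_0^1D_n([0,y])\,(\Psi_n(y)-1)\,dy .
$$

Then $Z_s=0$. By Lemma A.1, the conditional mean of $Z_n-Z_{n-1}$ is $\langle a_n,G_n^s\rangle+\Gamma_n^s$.

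Subtracting $zy$ from $D_n([0,y])$ leaves $Z_n$ unchanged, and $\int|\Psi_n-1|\le2$. Hence $|Z_n|\le2\Delta_n^\circ$. The increments with $n\le\tau$ therefore sum to at most $4A$. Take expectations and sum over $s$.

*Proof of (A.3).* Apply (B.3) with $j+1$ in place of $j$. Since $\psi_J$ is constant on intervals of higher level, $h_J$ vanishes outside $J$, and

$$
|h_J-8^{-j}\varphi_J|\le\sum_{i>j}\theta2^{i-j-1}8^{-i}\le\theta8^{-j}.
$$

In particular $|h_J|\le2\cdot8^{-j}$, so

$$
\sum_{J\text{ of level }j}|\langle a_n,\varphi_J\rangle\langle a_n,h_J\rangle|\le2\Lambda^28^{-2j}.
$$

Let $\omega$ be the total length of the intervals of level $j$ that are not live at time $n-1$. By (B.1),

$$
\Gamma_n^s\ge\varepsilon\gamma8^{-j}\big(\kappa-\Lambda\omega-\theta-2\Lambda^28^{-j}\big).
$$

By (B.2) and the choice of constants, each of the three subtracted terms has mean at most $\kappa/8$ when $k$ is large. Since $P(n\le\tau)\ge1/2$, we obtain $E\,1\{n\le\tau\}\Gamma_n^s\ge\varepsilon\gamma8^{-j}\kappa/8$.

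*Proof of (A.4).* For $n\in W^s_j$, the part of (B.4) of level $i$ has norm at most $2^{i-j}8^{-i}$. The part of $\sum_sG^s_n$ of level $i$ therefore has norm at most

$$
\sum_{j\le i}m8^j\,2^{i-j}8^{-i}\le2m .
$$

The levels are orthogonal, and there are at most $k$ of them. ∎

## Appendix C. Proof of Lemma A.2 for several covariates

Let $d\ge2$, and regard the cube as a torus. The *shape* of a frequency $\xi\in\mathbb Z^d$ is the vector $r$ with

$$
r_l=\lfloor\log_2\max(1,|\xi_l|)\rfloor .
$$

Its *level* is $|r|=\sum_lr_l$. The frequencies of shape $r$ form a product set $\Xi_r$, whose $l$th factor has between $2\cdot2^{r_l}$ and $3\cdot2^{r_l}$ elements. There are at most $(i+1)^{d-1}$ shapes of level $i$. Write $P_i$, $P_{<j}$ and $P_{\ge j}$ for the Fourier projections onto the indicated levels.

With $\{\cdot\}$ denoting fractional part, put

$$
S(x)=\prod_{l=1}^d\big(\tfrac12-\{x_l\}\big),\qquad F_n(y)=\sum_{i\le n}T_iS(y-X_i).
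$$

For $x,y\in[0,1)$,

$$
\tfrac12-\{y-x\}=\big(\tfrac12-y\big)+\int_0^11\{x>u\}\,du-1\{x>y\}.
$$

Thus $S(y-\cdot)$ is a signed mixture of indicators of boxes, with total weight at most $3^d$. It also has integral zero. Therefore

$$
\sup_y|F_n(y)|\le3^d\Delta_n^\circ . \tag{C.1}
$$

The coefficient $\hat S(\xi)$ vanishes if some $\xi_l=0$, and otherwise has modulus $\prod_l(2\pi|\xi_l|)^{-1}$. In particular,

$$
|\hat S(\xi)|\le1/|\Xi_r|\le2^{-|r|}\qquad\text{for }\xi\in\Xi_r . \tag{C.2}
$$

Write $S_j=P_jS$, $S_{\ge j}=P_{\ge j}S$ and $e_j=\|S_j\|^2$. For $k/2\le j\le k$, summing the coefficients gives

$$
\sup|S_j|\le(k+1)^{d-1},\qquad ck^{d-1}2^{-j}\le e_j\le\|S_{\ge j}\|^2\le Ck^{d-1}2^{-j}. \tag{C.3}
$$

Let $0<\delta\le2^{-d}/10$ be a constant chosen later. The constants $C$ below do not depend on $\delta$. Put

$$
\alpha=\delta^2k^{1-d},\qquad\gamma=\sqrt{\alpha/m}.
$$

Then $\alpha(k+1)^{d-1}\le1/10$. Since $m\ge k^{d-1}$, we also have $\gamma(k+1)^{d-1}\le1$.

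Fix $s$, and write $j(t)$ for the level of the window that contains $t$. Define $\Psi_n=1$ for $n\le s$, and

$$
\Psi_n(y)=\prod_{t=s+1}^n\big(1+\gamma\sigma_tS_{j(t)}(y-U_t)\big),\qquad s<n\le s+\ell .
$$

For each $y$, this is a nonnegative martingale with mean one. We need two estimates. The first says that $\Psi_n-1$ has little weight at the levels whose windows have not yet begun.

**Lemma C.1.** *If $n$ is no later than the end of $W_j^s$, then*

$$
E\|P_{<j}(\Psi_n-1)\|^2\le C\delta^2/k, \tag{C.4}
$$

$$
E\|P_i(\Psi_n-1)\|^2\le C\delta^22^{(i-j)/2}\qquad\text{for } i\ge j, \tag{C.5}
$$

$$
E\|\Psi_n\|^2\le e^{(k+1)/10}. \tag{C.6}
$$

*Proof.* By independence,

$$
E\,\Psi_n(y)\Psi_n(y')=\prod_t\big(1+K_t(y-y')\big),\qquad\hat K_t=\gamma^2|\hat S_{j(t)}|^2\ge0 .
$$

Let $K=\sum_tK_t$. Since all Fourier coefficients are nonnegative, expanding the product gives

$$
E\,\big|\widehat{(\Psi_n-1)}(\xi)\big|^2\le\sum_{q\ge1}\frac{\hat K^{*q}(\xi)}{q!}, \tag{C.7}
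$$

where $*q$ denotes a convolution power. Let $\pi_v$ be the uniform distribution on $\Xi_v$. The window of level $i$ has length $m2^i$, so (C.2) gives

$$
\hat K\le\alpha\sum_{j\le|v|\le k}\pi_v .
$$

In particular $K(0)\le\alpha(k+1)^d\le(k+1)/10$, which proves (C.6).

Fix a shape $r$ and sum (C.7) over $\xi\in\Xi_r$. The term $q=1$ contributes at most $\alpha$, and it vanishes if $|r|<j$.

For $q\ge2$, take shapes $v^1,\ldots,v^q$, and let $u$ be the coordinatewise maximum of $r,v^1,\ldots,v^q$. In each coordinate, the atoms of a convolution are no larger than those of its most dispersed factor. The coordinates are independent, so

$$
(\pi_{v^1}*\cdots*\pi_{v^q})(\Xi_r)\le2^d\,2^{|r|-|u|}.
$$

Let $\nu(u)$ be the number of shapes $v\le u$ with $j\le|v|\le k$. At most $\nu(u)^q$ tuples give rise to $u$. If $|u|<j$, then $\nu(u)=0$. Otherwise put $h=|u|-j+1$. We have

$$
\nu(u)\le h^d,\qquad\alpha\nu(u)\le\alpha h(k+1)^{d-1}\le h/10 .
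$$

The first bound holds because each coordinate of $u-v$ lies in $\{0,\ldots,h-1\}$. The second holds because at most $h$ levels occur. It follows that

$$
\sum_{q\ge2}\frac{(\alpha\nu(u))^q}{q!}\le\alpha^2h^{2d}e^{h/10}\le C\alpha^22^{(|u|-j)/4}.
$$

The terms with $q\ge2$ therefore contribute at most

$$
C\alpha^2\sum_{u\ge r}2^{|r|-|u|}\,2^{(|u|-j)/4}\le C\alpha^22^{(|r|-j)/4}.
$$

Summing over $|r|<j$ gives at most $C\alpha^2k^{d-1}=C\delta^4k^{1-d}$. This proves (C.4), because $d\ge2$. For $i\ge j$, the number of shapes of level $i$ is at most $Ck^{d-1}2^{(i-j)/4}$. Each contributes at most $C\alpha2^{(i-j)/4}$, which proves (C.5). ∎

**Lemma C.2.** *Let $k/2\le j\le k$ and $Q=S_{\ge j}S_j$. Then $\int Q=e_j$, and every frequency $\xi$ of level $i$ satisfies*

$$
|\hat Q(\xi)|\le Ce_j\,2^{-(i-j)_+/2}.
$$

*Proof.* The first claim follows from orthogonality. By (C.2),

$$
|\hat Q(\xi)|\le\sum_{|v|=j}\ \sum_\zeta\pi_v(\zeta)\,|\hat S_{\ge j}(\xi-\zeta)| .
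$$

Since $|\hat S_{\ge j}|\le2^{-j}$, this proves the bound for $i\le j$. For $i>j$, use instead

$$
|\hat S_{\ge j}(\xi-\zeta)|\le2^{-j/2}\prod_l\max(1,|\xi_l-\zeta_l|)^{-1/2}.
$$

Let $r$ be the shape of $\xi$. Under $\pi_v$, the $l$th factor has mean at most $C2^{-r_l/2}$. Indeed, if $r_l\ge v_l+2$, then $|\xi_l-\zeta_l|\ge2^{r_l-1}$. Otherwise the mean is taken over at least $2^{v_l}$ distinct integers, so it is at most $C2^{-v_l/2}\le C2^{-r_l/2}$.

Hence $|\hat Q(\xi)|\le Ck^{d-1}2^{-j/2}2^{-i/2}$, and (C.3) completes the proof. ∎

We now define the objects of Lemma A.2. For $n\in W^s_j$, put

$$
G_n^s(x)=\int S_{\ge j}(y-x)\Psi_{n-1}(y)\,dy,
$$

$$
H(u,x)=\gamma\int S_{\ge j}(y-x)S_j(y-u)\Psi_{n-1}(y)\,dy,
$$

and set $\Gamma_n^s=\Gamma_n(H)$. Then $\int G_n^s=0$. Let

$$
Z_n^j=\langle F_n,P_{\ge j}\Psi_n\rangle .
$$

By Lemma A.1, the conditional mean of $Z^j_n-Z^j_{n-1}$ is $\langle a_n,G_n^s\rangle+\Gamma_n^s$.

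*Proof of (A.2).* Let $s_j$ be the last time before $W_j^s$. If $\tau\le s$, there are no increments to sum. Otherwise let $\rho=\min(\tau,s+\ell)$, and let $j^*$ be the level of the window that contains $\rho$. Since $Z_s^k=0$, the increments up to time $\rho$ sum to

$$
Z_\rho^{j^*}-\sum_{k/2\le j<k}1\{s_j<\tau\}\,\langle P_jF_{s_j},P_j\Psi_{s_j}\rangle . \tag{C.8}
$$

Write $P_{\ge j}\Psi=(\Psi-1)-P_{<j}(\Psi-1)$. By (C.1) and the nonnegativity of $\Psi_\rho$,

$$
|Z_\rho^{j^*}|\le CA\Big(1+\int\Psi_\rho+\|P_{<j^*}(\Psi_\rho-1)\|\Big).
$$

Optional stopping gives $E\,1\{\tau>s\}\int\Psi_\rho\le1$. For fixed $j$, the process $\|P_{<j}(\Psi_n-1)\|^2$ is a submartingale. Its mean at time $\rho$, on the event $j^*=j$, is therefore at most its mean at the end of $W_j^s$. Summing (C.4) over $j$ gives

$$
E\,1\{\tau>s\}\,\|P_{<j^*}(\Psi_\rho-1)\|^2\le C .
$$

Thus the first term of (C.8) contributes at most $CA$ in expectation for each $s$.

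It remains to bound the sum in (C.8), which we do for all $s$ together. For fixed $j$, the map $s\mapsto s_j$ is injective. Orthogonality and (C.1) therefore give

$$
\sum_s\sum_jE\,1\{s_j<\tau\}\|P_jF_{s_j}\|^2\le\sum_{n\le M}E\,1\{n<\tau\}\|F_n\|^2\le CMA^2 .
$$

Since $s_j$ is the end of $W^s_{j+1}$, (C.4) gives $E\|P_j\Psi_{s_j}\|^2\le C/k$. These means sum to at most $CM$ over $s$ and $j$. By Cauchy–Schwarz, the remaining terms contribute at most $CMA$.

*Proof of (A.3).* Write $\Psi=\Psi_{n-1}$. Since $\int\lambda_n=1$ and $\int Q=e_j$,

$$
\frac{\Gamma_n^s}{\varepsilon\gamma}=e_j+\langle\lambda_n*Q,\Psi-1\rangle-\big\langle(a_n*S_{\ge j})(a_n*S_j),\Psi\big\rangle . \tag{C.9}
$$

By Lemma C.2 and $\|\lambda_n\|\le\Lambda$, the second term on the right has absolute value at most

$$
Ce_j\Big(\|P_{<j}(\Psi-1)\|+\sum_{i\ge j}2^{-(i-j)/2}\|P_i(\Psi-1)\|\Big).
$$

By (C.4) and (C.5), this has mean at most $C\delta e_j$.

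For the third term, (C.2) and (C.3) give

$$
\sup|a_n*S_{\ge j}|\le C\sqrt{e_j},\qquad\|a_n*S_j\|\le\Lambda2^{-j}.
$$

By (C.6) and $j\ge k/2$, its mean absolute value is at most

$$
C\sqrt{e_j}\,2^{-j}e^{k/20}\le Ce_j\,2^{-k/4}e^{k/20}.
$$

The factor $2^{-k/4}e^{k/20}$ tends to zero. Fix $\delta$ small, and then take $k$ large, so that the two error terms in (C.9) have total mean absolute value at most $e_j/4$. Since $P(n\le\tau)\ge1/2$,

$$
E\,1\{n\le\tau\}\Gamma_n^s\ge\varepsilon\gamma e_j/4\ge c\,m^{-1/2}k^{(d-1)/2}2^{-j}.
$$

*Proof of (A.4).* Let $n\in W_j^s$. Then $P_iG^s_n=0$ for $i<j$. For $i\ge j$, (C.2) and (C.5) give

$$
\big(E\|P_iG_n^s\|^2\big)^{1/2}\le C2^{-i}2^{(i-j)/4}.
$$

At most $m2^j$ starting times have $n\in W^s_j$. By Minkowski's inequality,

$$
\Big(E\Big\|P_i\sum_sG_n^s\Big\|^2\Big)^{1/2}\le Cm\sum_{j\le\min(i,k)}2^{-3(i-j)/4}\le Cm\,2^{-3(i-k)_+/4}.
$$

Squaring and summing over $i$ proves (A.4). ∎
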